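# The failure of mean-field behaviour for oriented percolation in at most four spatial dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study oriented bond percolation on $\mathbb Z^d\times\mathbb Z_+$ with any finite symmetric set of steps. Mean-field theory predicts that the susceptibility $\chi(p)$ is of order $(p_c-p)^{-1}$, and this is known for spread-out models when $d\ge5$. We prove that the prediction fails whenever $d\le4$. The supremum of $(p_c-p)\chi(p)$ over $p\le p_c-1/N$ is at least $(\log N)^c$ for $d\le3$, and at least $(\log\log N)^c$ for $d=4$.

It follows that, for $d\le4$, the critical mean generation size is unbounded, the mean-field law for the cluster volume fails, and the triangle diagram diverges. The existence of critical exponents is not assumed.

**Contents.** 1. Introduction. 2. Notations and main results. 3. Pivotal bonds and the spread of paths. 4. Bounding the two-point function. 5. Failure of the mean-field laws. 6. Appendix: Proof of Lemma 4.2.

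## 1 Introduction

Oriented percolation is the standard lattice model of a population that may survive or die out. Physicists have long held that its critical behaviour is that of a branching random walk precisely when the spatial dimension exceeds four. The lace expansion confirms the high-dimensional half of this picture for spread-out models. In low dimensions, the available arguments assume that several critical exponents exist, and they do not reach dimension four itself.

In this paper we treat the low-dimensional half without such assumptions. Let $\tau_n(x)$ be the critical probability that the origin is connected to the site $x$ at time $n$. The expected number of routes that bypass a given point of an open path is controlled by
$$
G=\sum_n n\,\max_x\tau_n(x).\tag{1.1}
$$
If $\tau_n$ has mass of order one and spreads diffusively, then $\max_x\tau_n(x)$ is at least of order $n^{-d/2}$, and $G$ diverges for $d\le4$. We show that the mean-field law for the susceptibility makes $G$ finite, and that finiteness of $G$ makes the spread at most diffusive. Both steps are quantitative.

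Section 2 defines the model and states Theorems 2.1 and 2.2. It also assigns a weight to each path, by selecting one open path for every connection.

In Section 3 we apply Bessel's inequality to connection events. This shows that a selected path with many pivotal bonds has a well-spread displacement.

That estimate holds for each path length separately, and paths of different lengths could in principle look unlike one another. In Section 4 we insert pieces of paths of every length into one long connection. A single Bessel inequality then covers all scales, and Theorem 4.1 bounds a truncation of $G$. The bookkeeping for the insertion is left to the Appendix.

In Section 5 we split a path at its maximum to obtain the diffusive bound, and deduce the two theorems.

## 2 Notations and main results

### 2.1 General definitions

Let $d\ge1$, and let $D\subset\mathbb Z^d$ be finite, with $D=-D$ and $|D|\ge2$. There is a bond from $(x,n)$ to $(y,n+1)$ when $y-x\in D$. The bonds from time $n$ to time $n+1$ form *slice* $n$. A bond $e$ has tail $e^-$ and head $e^+$. Bonds are open independently with probability $p$.

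We write $u\to v$ if an open oriented path leads from $u$ to $v$. Let $o=(0,0)$ and $\mathcal C=\{v:o\to v\}$, and set
$$
\tau_n^p(x)=\mathbb P_p\big(o\to(x,n)\big),\qquad \theta_n^p=\mathbb P_p(\mathcal C\text{ reaches time }n),\qquad \chi(p)=\mathbb E_p|\mathcal C| .
$$
The critical value $p_c=\inf\{p:\mathbb P_p(|\mathcal C|=\infty)>0\}$ lies in $(0,1)$; see [6]. We omit the index $p$ when $p=p_c$. Norms and convolutions are taken on $\mathbb Z^d$, so that $\|\tau_n\|_1$ is the critical mean size of generation $n$.

Different slices are independent, whence $\tau^p_{n+m}\le\tau^p_n*\tau^p_m$. This has two consequences. First,
$$
\|\tau_n\|_1\ge1,\tag{2.1}
$$
since otherwise $\|\tau^p_k\|_1$ would tend to zero for some $p>p_c$. Second, on averaging $2\|\tau_n^p\|_1^{1/2}\le\|\tau^p_k\|_1+\|\tau^p_{n-k}\|_1$ over $k$, we obtain
$$
\|\tau^p_n\|_1\le\Big(\frac1{n+1}\sum_{k=0}^n\|\tau_k^p\|_1\Big)^2.\tag{2.2}
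$$
The model is invariant under time reversal. We use Russo's formula, and Harris' inequality that increasing functions of independent variables are positively correlated [8]. The constants $c,C>0$ depend only on $d$ and $D$, and may change from line to line.

### 2.2 Statement of theorems

**Theorem 2.1.** *There is $c>0$ such that, for all large $N$,*
$$
\sup_{p\le p_c-1/N}(p_c-p)\chi(p)\ \ge\
\begin{cases}(\log N)^c&\text{if }d\le3,\\ (\log\log N)^c&\text{if }d=4.\end{cases}
$$

**Theorem 2.2.** *Let $d\le4$ and $p=p_c$. Then:*

1. $\sup_n\|\tau_n\|_1=\infty$;
2. $\sup_V V^{1/2}\,\mathbb P(|\mathcal C|\ge V)=\infty$;
3. *the triangle diagram $\nabla=\sum_{u,v}\mathbb P(o\to u)\,\mathbb P(u\to v)\,\mathbb P(o\to v)$ is infinite.*

**Remark.** The restriction $d\le4$ cannot be relaxed. For $d\ge5$ and $D$ a sufficiently large box, $(p_c-p)\chi(p)$ is bounded [14].

### 2.3 Some lemmas

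A path of length $n$ is a sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ with steps in $D$. Unless placed otherwise, it starts at $o$. Subpaths $\gamma[s,s']$ are translated to start at $o$, and $\alpha\beta$ denotes concatenation. Fix an ordering of $D$.

**Definition.** A path is *least* if it is open and its sequence of steps is lexicographically first among the open paths with the same endpoints. Let $w_p(\gamma)$ be the probability that $\gamma$ is least. Let $w_p^b(\gamma)$ be the probability that, in addition, its bond in slice $b$ is pivotal for the connection between its endpoints. For a set $\mathcal A$ of paths of a given length, $w_p[\mathcal A]$ and $w_p^b[\mathcal A]$ denote the sums of these weights over $\mathcal A$.

A *bypass* of $\gamma$ from $s$ to $s'$ is an open path from $(\gamma_s,s)$ to $(\gamma_{s'},s')$, where $s'\ge s+2$, that meets $\gamma$ only at its ends. It is a *detour* if its first step precedes the step that $\gamma$ takes at time $s$. An open path is least exactly when it has no detour.

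**Lemma 2.3.** *For paths of length $n$,*
$$
\tau_n^p(x)=w_p[\gamma_n=x],\qquad \frac{d}{dp}\tau_n^p(x)=\frac1p\sum_{b=0}^{n-1}w_p^b[\gamma_n=x].\tag{2.3}
$$
*For any paths $\alpha,\eta,\beta$,*
$$
w_p(\alpha\beta)\le w_p(\alpha)w_p(\beta),\qquad w_p^{|\alpha|+b}(\alpha\eta\beta)\le w_p(\alpha)\,w_p^b(\eta)\,w_p(\beta).\tag{2.4}
$$
*At $p_c$, with $G_n=\sum_{k\le n}k\|\tau_k\|_\infty$,*
$$
w(\alpha\beta)\ge e^{-CG_n}\,w(\alpha)w(\beta)\qquad\text{if }|\alpha|+|\beta|\le n.\tag{2.5}
$$

**Proof.** Each connection has exactly one least path, and this path contains every open pivotal bond. With Russo's formula, this gives (2.3). Subpaths of a least path are least, and a pivotal bond remains pivotal for a subpath containing it. Independence of slices gives (2.4).

For (2.5), condition on $\gamma=\alpha\beta$ being open. The absence of a given kind of detour is a decreasing event in the remaining bonds. By Harris' inequality,
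$$
w(\gamma)\ge w(\alpha)w(\beta)\prod_{s<|\alpha|<s'}\big(1-\tau_{s'-s}(\gamma_{s'}-\gamma_s)\big).
$$
Each $\tau$ here is at most $\theta_1<1$, and at most $k$ pairs have $s'-s=k$. $\square$

**Definition.** For $K\ge2$, *hypothesis $H(K,N)$* is the statement that $\chi(p)\le K/(p_c-p)$ for $0\le p\le p_c-1/N$. Under this hypothesis, $Q$ denotes a quantity of the form $K^C$, which may change from line to line.

**Lemma 2.4.** *Assume $H(K,N)$, and let $1\le n\le N$. Then*
$$
\|\tau_n\|_1\le Q,\qquad\theta_n\le Q/n,\qquad\|\tau_n\|_\infty\le Q/n^2.
$$
*Moreover, $\|\tau_n^p\|_1\le1/8$ if $0\le p\le p_c-3K/n$.*

**Proof.** The last claim follows from (2.2). Independent thinning gives $\tau_k^p\ge(p/p_c)^k\tau_k$. Taking $p=p_c-1/n$, we find for $n\ge2/p_c$ that $\sum_{k\le n}\|\tau_k\|_1\le CKn$. The first claim now follows from (2.2).

For the second, examine the bonds leaving $\mathcal C$ in slices $0,\dots,n-1$. Suppose that $X$ of them are open and $Y$ closed, and put $Z=X/p-Y/(1-p)$. The derivative of $\theta_n^p$ is $\mathbb E_p[Z;\ \mathcal C\text{ reaches time }n]$. Since $Z$ is a sum of martingale differences,
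$$
\mathbb E_pZ^2=\frac{\mathbb E_p(X+Y)}{p(1-p)}\le Qn\qquad\text{for }p\in[p_c/2,p_c].
$$
By Cauchy–Schwarz, $\sqrt{\theta_n^p}$ has derivative at most $Q\sqrt n$ on this interval.

We may assume that $n\ge12K/p_c$. Take $p=p_c-3K/\lceil n/2\rceil$. Then $\theta_n^p\le\|\tau^p_{\lceil n/2\rceil}\|_1\,\theta_{\lfloor n/2\rfloor}\le\theta_{\lfloor n/2\rfloor}/8$. Thus $u_n=\sqrt{n\theta_n}$ satisfies $u_n\le\sqrt{3/8}\,u_{\lfloor n/2\rfloor}+Q$, and $u_n\le Q$ by induction.

Finally, a connection from $o$ to $(x,n)$ requires that $o$ be connected to the middle time, and that $(x,n)$ be reached from it. Hence $\tau_n(x)\le\theta_{\lfloor n/2\rfloor}\theta_{\lceil n/2\rceil}$. $\square$

### 2.4 Notes on the upper critical dimension

The critical dimension four was predicted by Obukhov [15]. The general lower bound $\chi(p)\ge c/(p_c-p)$ goes back to Aizenman and Newman [1]. Barsky and Aizenman [2] formulated the triangle condition for oriented models, under which the mean-field laws hold. Nguyen and Yang [14] verified it for spread-out models with $d\ge5$, and van der Hofstad and Slade [9] identified the scaling limits of their connectivity functions. Chen, Handa and Kamijima [3] treat the body-centred cubic lattice for $d\ge9$.

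The closest earlier result is due to Sakai [18]. Assuming that the critical exponents exist, he proves hyperscaling inequalities which prevent all of them from taking mean-field values when $d<4$. These inequalities involve the exponent for spatial spread. For $d=2,3$ they therefore leave open whether the susceptibility itself obeys the mean-field law, and for $d=4$ they are consistent with it. For $d=1$, Sakai [19] proves a hyperscaling equality using the box-crossing property.

We know of no earlier proof that $(p_c-p)\chi(p)$ is unbounded in any of the dimensions two, three and four. For the Ising model in dimensions three and four, divergence of the bubble diagram was proved by Duminil-Copin and Panis [5], using reflected random currents.

## 3 Pivotal bonds and the spread of paths

In Sections 3, 4 and 6 we assume $H(K,N)$. We also assume that $N$ exceeds whatever fixed power of $K$ is needed; otherwise Theorem 4.1 below is empty.

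### 3.1 A Bessel inequality

Fix $n\le N$ and $p\in[p_c/2,p_c]$. Let $F_x$, for $x\in\mathbb Z^d$, be increasing integer-valued functions of finitely many bonds in slices $0,\dots,n-1$, all but finitely many of them zero. Write $\partial_eF_x$ for the value of $F_x$ with $e$ open minus its value with $e$ closed.

For $0\le s<t\le n$, let $\mathcal G_{s,t}$ be generated by the bonds outside slices $s,\dots,t-1$. Set
$$
B(s,t)=\sum_x\ \sum_{e\text{ in slice }s}\mathbb E\Big[\big(\mathbb E[\partial_eF_x\mid\mathcal G_{s,t}]\big)^2\Big].
$$

**Lemma 3.1.**

1. *For each $t$, we have $\sum_{s<t}B(s,t)\le C\sum_x\mathbb EF_x^2$.*
2. *Let $0\le a\le s<t\le u\le n$. For $e$ in slice $s$, let $E(x,e,y,y')$ be events, possibly involving auxiliary randomness, on which*
$$
\partial_eF_x\ge1,\qquad o\to(y,a)\to e^-,\qquad e^+\to(y',u)\to(x,n).
$$
*Suppose that, for each $x$ and $e$, at most $L$ of these events occur at once. Then $\pi(z)=\sum_{x,e,y}\mathbb P(E(x,e,y,y+z))$ satisfies*
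$$
\|\pi\|_2^2\le Q\,L^2\,\theta_{u-t}\,B(s,t).
$$

**Proof.** Expand $F_x=\sum_S\hat F_x(S)\prod_{e\in S}(\omega_e-p)/\sqrt{p(1-p)}$, where $\omega_e$ is the indicator that $e$ is open. Then $p(1-p)B(s,t)$ is the sum of $\hat F_x(S)^2$ over all $x$ and certain sets $S$. These are the sets with exactly one bond in slice $s$ and none in slices $s+1,\dots,t-1$. For fixed $t$, each $S$ is counted for at most one $s$. Parseval's identity gives part 1.

For part 2, put $X(x,e,y,y')=\mathbb P(E(x,e,y,y')\mid\mathcal G_{s,t})$. This vanishes off the $\mathcal G_{s,t}$-measurable event on which:

- $o\to(y,a)\to e^-$;
- some vertex at time $t$ is connected to $(y',u)$;
- $(y',u)\to(x,n)$.

These three conditions are independent, and the second has probability at most $\theta_{u-t}$. For fixed $z=y'-y$, the probabilities of these events sum over $x,e,y$ to at most $Q\theta_{u-t}$. Cauchy–Schwarz gives
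$$
\pi(z)^2\le Q\theta_{u-t}\sum_{x,e,y}\mathbb E\,X(x,e,y,y+z)^2 .
$$
Sum over $z$, and use $\sum_{y,y'}X^2\le(\sum_{y,y'}X)^2\le L^2(\mathbb E[\partial_eF_x\mid\mathcal G_{s,t}])^2$. $\square$

For paths of length $n$, and $i,j\ge1$, define
$$
\pi^+_{b,j}(z)=w_p^b[\gamma_{b+j}-\gamma_b=z],\qquad\pi^-_{b,i}(z)=w_p^b[\gamma_b-\gamma_{b-i}=z].
$$
We claim that
$$
\sum_{b,j}j\|\pi^+_{b,j}\|_2^2+\sum_{b,i}i\|\pi^-_{b,i}\|_2^2\le Qn.\tag{3.1}
$$

Let $F_x$ be the indicator of $o\to(x,n)$. Apply part 2 with $a=s=b$, $t=b+\lceil j/2\rceil$ and $u=b+j$. The events are that $e$ is open and pivotal, and that the least path is at $y$ and $y'$ at times $a$ and $u$. Then $L=1$, and $j\|\pi^+_{b,j}\|_2^2\le Q\,B(b,b+\lceil j/2\rceil)$. Part 1, summed over $t$, bounds the first sum in (3.1).

The rule used to select the open path played no role here. By time reversal, the same bound holds for the kernels $w_p^b[\gamma_{b+1}-\gamma_{b-i}=z]$. Each $\pi^-_{b,i}$ is at most a sum of $|D|$ translates of such a kernel. This proves (3.1).

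### 3.2 Regular times

Keep $n$ and $p$ as above, and let $\varepsilon\in(0,1)$. Put $\delta=\varepsilon/(2\max_{k\le N}\|\tau_k\|_1)$.

**Definition.** Let $\gamma$ be a path of length $n$, and write $\alpha=\gamma[0,b]$ and $\beta=\gamma[b,n]$. The index $b\in\{0,\dots,n-1\}$ is *good* for $\gamma$ if
$$
\sum_{\beta'}w_p^b(\alpha\beta')\ge\delta\,w_p(\alpha)\qquad\text{and}\qquad\sum_{\alpha'}w_p^b(\alpha'\beta)\ge\delta\,w_p(\beta),
$$
where $|\alpha'|=b$ and $|\beta'|=n-b$. An interval $[s,s']$ of length $k=s'-s$ is *sparse* if $k\ge8/\varepsilon$ and fewer than $\varepsilon k$ of the indices $s,\dots,s'-1$ are good. An index is *regular* if it is good and lies in no sparse interval. For $s<s'$, set
$$
\mu(s,s')=\max_z\,w_p\big[[s,s']\text{ is not sparse},\ \gamma_{s'}-\gamma_s=z\big].
$$

**Lemma 3.2.** *With $Q$ independent of $\varepsilon$,*
$$
\sum_bw_p^b[b\text{ is not regular}]\le Q\varepsilon n,\qquad\sum_{s<s'}(s'-s)\,\mu(s,s')\le Q\varepsilon^{-C}n .
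$$

**Proof.** Summing over the prefixes and suffixes that violate goodness gives $w_p^b[b\text{ is not good}]\le\varepsilon$.

For a fixed path, choose a family of sparse intervals that has the same union as all of them and covers no integer more than twice. A sparse interval of length $k$ contains at most $\varepsilon k+1\le2\varepsilon k$ good indices. So at most $8\varepsilon n$ indices are good but not regular. Since $w_p^b\le w_p$, the first bound follows.

Intervals with $k<8/\varepsilon$ contribute at most $Q\varepsilon^{-2}n$ to the second sum. A longer interval that is not sparse has at least $\varepsilon k/2$ good indices $b$ for which $i=b-s$ and $j=s'-b$ are both at least $\varepsilon k/8$. By (2.4) and the definition of goodness,
$$
w_p[b\text{ is good},\ \gamma_{s'}-\gamma_s=z]\le\delta^{-2}(\pi^-_{b,i}*\pi^+_{b,j})(z)\le\delta^{-2}\|\pi^-_{b,i}\|_2\|\pi^+_{b,j}\|_2 .
$$
The longer intervals therefore contribute at most
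$$
\frac{2}{\varepsilon\delta^2}\sum_b\ \sum_{\varepsilon/8\le i/j\le8/\varepsilon}\|\pi^-_{b,i}\|_2\|\pi^+_{b,j}\|_2 .
$$
Bound each product by the sum of the two squares, and apply (3.1). $\square$

### 3.3 A reference path

**Lemma 3.3.** *There are $p_0\in[p_c/2,p_c]$, an integer $N_0\in[N/Q,N/2]$, and a random path $(\zeta_i)_{|i|\le N_0}$ with $\zeta_0=0$, having the following properties.*

1. *The restriction of $\zeta$ to any fixed interval equals a given path $\alpha$, up to translation, with probability at most $Qw_{p_0}(\alpha)$.*
2. *The numbers $\kappa_i=\max_z\max\{\mathbb P(\zeta_i=z),\mathbb P(\zeta_{-i}=z)\}$ satisfy $\sum_{i=1}^{N_0}i\kappa_i\le Q$.*

**Proof.** Consider paths of length $N$. By (2.1) and Lemma 2.4, $\|\tau_N^p\|_1$ increases by at least $7/8$ as $p$ goes from $p_c-3K/N$ to $p_c$. By (2.3), some $p_0$ in this interval has $\sum_b\sum_\gamma w_{p_0}^b(\gamma)\ge N/Q$.

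Each $b$ contributes at most $Q$. Choose $N_0/N$ and $\varepsilon$ to be of the order of sufficiently large negative powers of $K$. Lemma 3.2 then gives
$$
\sum_{b=N_0}^{N-N_0}w_{p_0}[b\text{ is regular}]\ge N/Q .
$$
So at least $N/Q$ of these indices have $w_{p_0}[b\text{ is regular}]\ge1/Q$. By the second bound of Lemma 3.2, one of them also satisfies $\sum_kk\,(\mu(b,b+k)+\mu(b-k,b))\le Q$.

Sample $\gamma$ with probability proportional to $w_{p_0}$ among the paths for which this $b$ is regular, and put $\zeta_i=\gamma_{b+i}-\gamma_b$. Property 1 follows from (2.4). Property 2 holds because no interval with endpoint $b$ is sparse. $\square$

## 4 Bounding the two-point function

**Theorem 4.1.** *In every dimension, hypothesis $H(K,N)$ implies*
$$
\sum_{n\le N/K^C}n\|\tau_n\|_\infty\le K^C .
$$

### 4.1 Anchors

We choose parameters $1/\varepsilon$, $\Lambda$, $R$, $1/\lambda$ and $L$ below. Each is a power of two that is at most $K^C$, and $R\ge4$. Once a parameter is fixed, it is absorbed into $Q$.

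Let $m$ be a power of two with $\max\{R/\varepsilon,6K/p_c\}\le m\le N_0$. Put
$$
\ell=m/R,\qquad g=\varepsilon\ell .
$$
Let $p\in[p_c-3K/m,p_c]$. Define the kernels
$$
T_{i,j}=\tau_i*\tau_j,\qquad U_k=\frac{p_c-p}{1-p}\sum_{i=0}^{k-1}\tau_i*\mathbf 1_D*\tau_{k-1-i}.
$$
By Lemma 2.4, $\|T_{i,j}\|_1\le Q$ and $\|U_k\|_1\le Qk/m$.

For a path $\gamma$ of length $m$ and an index $a$, set
$$
\begin{aligned}
I_a&=\sum_{s<a<s'}T_{a-s,s'-a}(\gamma_{s'}-\gamma_s),\\
J_a&=\sum_{i=1}^{N_0}\sum_{j\ge1}\mathbb E\big[T_{i,j}(\gamma_{a+j}-\gamma_a-\zeta_{-i})+T_{i,j}(\gamma_a-\gamma_{a-j}+\zeta_i)\big],\\
S_a&=\sum_{s\le a<s',\ s'-s\le2\ell}U_{s'-s}(\gamma_{s'}-\gamma_s).
\end{aligned}
$$
Terms involving times outside $[0,m]$ are omitted.

**Definition.** An *anchor* of $\gamma$ is a regular index $a$ with $I_a\le\Lambda$, $J_a\le\Lambda$ and $S_a\le1/8$. An anchor $b$ is *central* if each of $[b-\ell,b)$ and $(b,b+\ell]$ contains at least $4g$ anchors.

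We show that most pivotal bonds occur at central anchors. Suppose that $a\in[s,s']$, that $s<s'$, and that $f\ge0$. Then
$$
\sum_\gamma w_p(\gamma)\,\mathbf 1\{a\text{ is regular}\}\,f(\gamma_{s'}-\gamma_s)\le\|f\|_1\,\mu(s,s').
$$
Apply this to $I_a$, to $S_a$, and to the terms of $J_a$ with $j>i$. Each term of $J_a$ with $j\le i$ is at most $Q\kappa_i$, for every $\gamma$. Lemmas 3.2 and 3.3 give
$$
\sum_a\sum_\gamma w_p(\gamma)\,\mathbf 1\{a\text{ is regular}\}\,\big(I_a+J_a+R\,S_a\big)\le Q\varepsilon^{-C}m .
$$
Given $\varepsilon$, we may thus choose $\Lambda$ and $R$, of size at most $Q\varepsilon^{-C}$, so that
$$
\sum_aw_p[a\text{ is regular but not an anchor}]\le\varepsilon m .
$$

Divide the indices into $R$ blocks of length $\ell$. In each block, only the first $4g$ and last $4g$ anchors can fail to be central. So each path has at most $8\varepsilon m$ anchors that are not central. With Lemma 3.2, this gives $\sum_bw_p^b[b\text{ is not central}]\le Q\varepsilon m$, where $Q$ does not depend on the parameters.

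We now fix $\varepsilon$, and with it $\Lambda$ and $R$, so that
$$
\frac{6K}{p_c\,m}\sum_bw_p^b[b\text{ is not central}]\le\frac18\tag{4.1}
$$
for all the values of $m$ and $p$ under consideration.

Call $q=(a,b,t,u)$ *admissible* if its entries lie in $[0,m]$, if $b-\ell\le a<b<t<u\le b+\ell$, and if all three consecutive gaps are at least $g$. A central anchor $b$ is the second entry of at least $g^3$ admissible quadruples of anchors. To see this, rank the anchors on each side of $b$ by their distance from $b$. Take $a$ and $t$ with ranks in $[g,2g)$, and $u$ with rank in $[3g,4g)$.

For admissible $q$, let $\mathcal N_q$ be the set of subpaths $\gamma[a,u]$ of those $\gamma$ for which all four entries of $q$ are anchors. Define
$$
\psi_{p,q}(z)=\sum_{\eta\in\mathcal N_q}w_p^{b-a}(\eta)\,\mathbf 1\{\eta_{u-a}=z\}.
$$

### 4.2 One inequality for all scales

At parameter $p_c$, with $n=2N_0$, let
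$$
W_x=\#\{y:\ o\to(y,N_0)\to(x,2N_0)\},\qquad F_x=\min\{W_x,L\}.
$$
Write $B_r=B(N_0-r,N_0)$ for this family, which does not depend on $m$. Since $\sum_x\mathbb EF_x^2\le L\|\tau_{N_0}\|_1^2$, Lemma 3.1 gives
$$
\sum_{r=1}^{N_0}B_r\le QL.\tag{4.2}
$$

Call $\ell$ *quiet* if $\ell\sum_{\lambda\ell<i\le N_0}\kappa_i\le\lambda$. The left-hand side, summed over all powers of two, is at most $(2/\lambda)\sum_ii\kappa_i$. So at most $Q/\lambda^2$ powers of two fail to be quiet.

**Lemma 4.2.** *The parameters $\lambda$ and $L$ may be chosen so that, for every $m$ with $\ell$ quiet, every $p\in[p_c-3K/m,p_c]$ and every admissible $q$,*
$$
\ell\,\|\psi_{p,q}\|_2^2\le Q\,B_{t-b}.
$$

The proof is given in the Appendix.

### 4.3 Proof of Theorem 4.1

Suppose that $m$ is in the range of Section 4.1 and that $\ell$ is quiet. Integrate (2.3) over $[p_c-3K/m,p_c]$, and separate the terms according to whether $b$ is central. By Lemma 2.4, (4.1) and (2.4), we have $\tau_m\le\rho+\varphi$, where $\rho\ge0$, $\|\rho\|_1\le1/4$, and
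$$
\varphi=\frac2{p_c\,g^3}\int_{p_c-3K/m}^{p_c}\ \sum_{q}\tau_a*\psi_{p,q}*\tau_{m-u}\ dp .
$$
For each $r\in[g,\ell]$, at most $m\ell^2$ admissible quadruples have $t-b=r$. By Lemma 4.2 and Cauchy–Schwarz,
$$
\|\varphi\|_2\le\frac{Q\ell^2}{g^3}\sum_{r=g}^{\ell}(B_r/\ell)^{1/2}\le\frac Qm\Big(\sum_{r=g}^\ell B_r\Big)^{1/2}.
$$

From $\tau_{2m}\le\tau_m*\tau_m$ we obtain $\|\tau_{2m}\|_2\le Q\|\varphi\|_2+\|\tau_m\|_2/4$. Thus $y_m=m^2\|\tau_m\|_2^2$ satisfies
$$
y_{2m}\le\frac12\,y_m+Q\sum_{r=g}^\ell B_r.\tag{4.3}
$$

At most $Q$ powers of two $m\le N_0$ have been excluded. For these we use $y_{2m}\le Q$, which follows from Lemma 2.4. Each $r$ lies in at most $1+\log_2(1/\varepsilon)$ of the ranges $[g,\ell]$. Summing (4.3) and using (4.2), we find that $\sum_my_m\le Q$, the sum being over powers of two up to $N_0$.

For $2m\le n<4m$ with $n\le N_0$, the bound $\tau_n\le\tau_m*\tau_m*\tau_{n-2m}$ gives $\|\tau_n\|_\infty\le Q\|\tau_m\|_2^2$. Hence $\sum_{n\le N_0}n\|\tau_n\|_\infty\le Q$. $\square$

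## 5 Failure of the mean-field laws

### 5.1 Theorem 2.1: the susceptibility

**Lemma 5.1.** *Assume $H(K,N)$. For $1\le n\le N/2$,*
$$
\sum_x|x|\,\tau_n(x)\le Q\,e^{CG_{2n}}\sqrt n .
$$

**Proof.** Fix a coordinate, and call its value the height. Let $\mathcal A$ be the set of paths of length at most $n$ whose last vertex is strictly higher than all earlier ones. Let $\mathcal B$ be the set of paths of length at most $n$ that never rise above their first vertex. Both sets contain the path of length zero. Write $w(\mathcal A)$ and $w(\mathcal B)$ for their total critical weights.

A path has at most one representation $\alpha\beta$ with $\alpha\in\mathcal A$ and $\beta\in\mathcal B$, since the cut must fall at its first maximum. By (2.5),
$$
w(\mathcal A)\,w(\mathcal B)\le e^{CG_{2n}}\sum_{k\le2n}\|\tau_k\|_1\le Q\,e^{CG_{2n}}\,n.\tag{5.1}
$$

Let $h$ be the sum of $\tau_n(x)$ times the positive part of the height of $x$. By symmetry, $h$ is also the corresponding sum for the negative part.

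Steps are bounded, so a path of length $n$ ending at height $r>0$ has at least $cr$ prefixes in $\mathcal A$. Splitting it after such a prefix and using (2.4) gives $h\le Q\,w(\mathcal A)$. Likewise, a path ending at height $-r$ has at least $cr$ suffixes in $\mathcal B$, so that $h\le Q\,w(\mathcal B)$. Now (5.1) bounds $h^2$. Sum over the coordinates. $\square$

**Proof of Theorem 2.1.** Let $K$ be the larger of $2$ and the supremum in the theorem, which we may assume finite. Then $H(K,N)$ holds. Let $N_1=\lfloor N/K^C\rfloor$ be as in Theorem 4.1, so that $G_{N_1}\le Q$. If $N_1<\sqrt N$, then $K\ge N^c$ and we are done.

Otherwise, let $n\le N_1/2$. By (2.1) and Lemma 5.1, $\tau_n$ gives mass at least $1/2$ to a ball of radius $e^Q\sqrt n$. So $\|\tau_n\|_\infty\ge e^{-Q}n^{-d/2}$, and
$$
\sum_{n\le N_1/2}n^{1-d/2}\le e^Q\,G_{N_1}\le e^{Q}.
$$
The left-hand side is at least $cN^{1/4}$ for $d\le3$, and at least $c\log N$ for $d=4$. Hence $K^C\ge\log N$ in the first case, and $K^C\ge\log\log N$ in the second. For large $N$ this forces $K>2$, and the theorem follows. $\square$

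### 5.2 Theorem 2.2: the critical quantities

**Part 1.** Suppose that $\|\tau_n\|_1\le K_0$ for all $n$, and let $p\le p_c$. For given $n$, $x$ and $b<n$, let $M$ count the bonds $e$ of slice $b$ with $o\to e^-$ and $e^+\to(x,n)$. This count does not depend on the states in slice $b$, and $\sum_x\mathbb E_pM\le|D|K_0^2$.

The expected number of pivotal bonds in slice $b$, open or closed, is $\mathbb E_p[M(1-p)^{M-1}]$. If $\|\tau_n^p\|_1\ge1/2$, then Markov's inequality gives
$$
\sum_x\mathbb P_p\big(1\le M\le4|D|K_0^2\big)\ge1/4 .
$$
By Russo's formula, $\frac d{dp}\|\tau_n^p\|_1\ge c_0n$ whenever $\|\tau_n^p\|_1\ge1/2$, where $c_0>0$ depends only on $K_0$, $d$ and $D$.

It follows that $\|\tau_n^p\|_1<1/2$ once $n>K_0/(c_0(p_c-p))$. For such $n$, submultiplicativity gives $\chi(p)\le2K_0n$. So $(p_c-p)\chi(p)$ is bounded, contrary to Theorem 2.1.

**Part 2.** Suppose that $\mathbb P(|\mathcal C|\ge V)\le C_0V^{-1/2}$ for all $V$. There is then $C_1$ such that, for $h\in(0,1)$,
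$$
\mathbb E(1-h)^{|\mathcal C|}\ge1-C_1\sqrt h,\qquad\mathbb E\big[|\mathcal C|(1-h)^{|\mathcal C|}\big]\le C_1/\sqrt h .
$$
Condition on a path $\gamma$ of length $k$ being open. Then $\mathcal C$ is the union of the clusters of its $k+1$ vertices, formed without the bonds of $\gamma$. For small $h$, Harris' inequality gives
$$
\mathbb E\big[(1-h)^{|\mathcal C|};\ \gamma\text{ is least}\big]\ge w(\gamma)(1-C_1\sqrt h)^{k+1}.
$$
Least paths from $o$ correspond bijectively to the vertices of $\mathcal C$. Sum over paths of length at most $n$, with $h=n^{-2}$. This gives $\sum_{k\le n}\|\tau_k\|_1=O(n)$. By (2.2), this contradicts part 1.

**Part 3.** We have $\nabla\ge\sum_n(n+1)\|\tau_n\|_2^2$. Both $\|\tau_{2n}\|_\infty$ and $\|\tau_{2n+1}\|_\infty$ are at most $|D|\,\|\tau_n\|_2^2$. So if $\nabla$ is finite, then so is $G$.

In that case (2.5) provides $c_1>0$ with $\|\tau_{kn}\|_1\ge(c_1\|\tau_n\|_1)^k$ for all $k$ and $n$. The left-hand side grows at most polynomially in $k$. Hence $\|\tau_n\|_1\le1/c_1$, again contradicting part 1. $\square$

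### 5.3 Related techniques

The variable $Z$ in Lemma 2.4 measures the balance between the open and closed bonds of a cluster. Its use to compare critical exponents is due to Newman [13], and was sharpened by Dewan and Muirhead [4] and Hutchcroft [11]. For unoriented percolation, Hutchcroft [10] showed that the mean-field volume bound implies the mean-field susceptibility bound; part 2 of Theorem 2.2 uses an oriented counterpart.

The expansion in Lemma 3.1 is the usual biased Fourier–Walsh expansion [16]. Lemma 5.1 adapts the Wiener–Hopf decomposition of a random walk at its maximum [7, Chapter XII]. Panis and Schapira [17] use a related summation over half-spaces to bound the susceptibility below by the square of a length, in high-dimensional unoriented percolation.

### 5.4 The size of the correction: rigorous results and conjecture

Our rates are not expected to be sharp. For $d\le3$, the product $(p_c-p)\chi(p)$ should grow as a power of $(p_c-p)^{-1}$. For $d=4$, it should grow as $|\log(p_c-p)|^{1/3}$; see [12].

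When $d=1$, the bounds $1\le\|\tau_N\|_1\le CN\|\tau_N\|_\infty\le Q/N$ do give a power of $N$ in Theorem 2.1. We do not obtain a power for $d=2$ or $3$. Nor do we show that the unbounded quantities in our theorems tend to infinity.

## 6 Appendix: Proof of Lemma 4.2

### 6.1 Outline

We place a path $\eta\in\mathcal N_q$ between two independent copies of the reference path. We show that, with conditional probability at least one half, the pivotal bond of $\eta$ affects the function $F_x$ of Section 4.2, and the two junctions can be located in few ways. Lemma 3.1 then applies.

### 6.2 Construction

Put $n=2N_0$, and shift the four times $a,b,t,u$ so that $t=N_0$. The shifted times lie in $[0,n]$, because $\ell\le N_0/4$.

Construct the critical configuration as the union of two independent ones. The *thin* configuration has parameter $p$ in slices $a,\dots,u-1$ and parameter $p_0$ elsewhere. The *sprinkled* configuration has the density needed to bring the union to $p_c$. In slices $a,\dots,u-1$ this density is $(p_c-p)/(1-p)$.

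Let $\gamma=\alpha\eta\beta$, where $|\alpha|=a$, $\eta\in\mathcal N_q$ and $|\beta|=n-u$. Let $E_\gamma$ be the event that, in the thin configuration, each of the three pieces is least, and the bond of $\eta$ in slice $b$ is pivotal between the endpoints of $\eta$. Then
$$
\mathbb P(E_\gamma)=w_{p_0}(\alpha)\,w_p^{b-a}(\eta)\,w_{p_0}(\beta).
$$
Given that $\gamma$ is open in the thin configuration, $E_\gamma$ is decreasing in the other thin bonds. It does not involve the sprinkling. By Harris' inequality, conditioning on $E_\gamma$ does not increase the mean of any increasing function of the bonds off $\gamma$.

The *width* at time $r$ is the number of $y$ with $o\to(y,r)\to(\gamma_n,n)$ in the critical configuration. Let $E'_\gamma$ be the part of $E_\gamma$ on which:

- the widths at times $a$, $t$ and $u$ are at most $L$;
- the critical configuration has no bypass from $s$ to $s'$ with $s\le b<s'\le t$.

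### 6.3 Estimating widths and bypasses

Fix $\eta$. Take for $\alpha$ the restriction of $\zeta$ to $[-a,0]$, and for $\beta$ the restriction of an independent copy of $\zeta$ to $[0,n-u]$. We bound the average of $\mathbb P(E_\gamma\setminus E'_\gamma\mid E_\gamma)$ over these choices.

**Widths.** A vertex off $\gamma$ that contributes to the width at time $r$ lies on a bypass. So the conditional mean of this width is at most
$$
1+\sum_{s<r<s'}T_{r-s,s'-r}(\gamma_{s'}-\gamma_s).\tag{6.1}
$$
Write $i=\max\{a-s,0\}$, $j=\max\{s'-u,0\}$ and $h=\max\{i,j\}$. If $h\ge1$, then averaging over the reference path corresponding to $h$ bounds the term in (6.1) by $Q\kappa_h$.

For $r=a$, the terms with $s'\le u$ have total average at most $J_a\le\Lambda$. The remaining terms have $i,j\ge1$, and their total average is at most $Q\sum_hh\kappa_h\le Q$. The case $r=u$ is the same, using $J_u$.

For $r=t$, the terms with $h=0$ sum to at most $I_t\le\Lambda$. There are at most $C\ell^2$ terms with $1\le h\le\ell$. Each has $s'-s\ge g$, and so is at most $Q/g^2$ by Lemma 2.4. For each $h>\ell$ there are at most $Ch$ terms, and together these contribute at most $Q\sum_hh\kappa_h$.

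All three widths thus have averaged conditional mean at most $Q$. We fix $L\le K^C$ so large that the averaged conditional probability of one of them exceeding $L$ is at most $1/4$.

**Bypasses with $s\ge a$.** On $E_\gamma$, no such bypass is open in the thin configuration, so it must contain a sprinkled bond. The existence of a bypass containing a sprinkled bond is an increasing event. Summing over the position of that bond, its probability is at most $U_{s'-s}(\gamma_{s'}-\gamma_s)$ for given $s$ and $s'$. These terms sum to at most $S_b\le1/8$.

**Bypasses with $s<a$.** There are at most $\ell$ choices of $s'$, and $s'-s\ge g$. With $i=a-s$, the averaged probability of each bypass is at most $Q\min\{g^{-2},\kappa_i\}$. Since $\ell$ is quiet, the total is at most
$$
Q\,\frac{\lambda\ell^2}{g^2}+Q\,\ell\sum_{\lambda\ell<i\le N_0}\kappa_i\le Q\lambda .
$$
Here $Q$ does not depend on $\lambda$. We fix $\lambda$ so that this is at most $1/8$.

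The average of $\mathbb P(E'_\gamma\mid E_\gamma)$ is therefore at least $1/2$. By property 1 of Lemma 3.3,
$$
\sum_{\alpha,\beta}\mathbb P(E'_{\alpha\eta\beta})\ge w_p^{b-a}(\eta)/Q.\tag{6.2}
$$

### 6.4 Applying the Bessel inequality

Let $E(x,e,y,y')$ be the union of the events $E'_\gamma$ over those $\gamma$ with $\gamma_a=y$, $\gamma_u=y'$ and $\gamma_n=x$ whose bond in slice $b$ is $e$. This union is disjoint, because the endpoints determine the three least paths.

On $E'_\gamma$, every open path from $o$ to $(\gamma_t,t)$ uses $e$, and $W_x\le L$. Closing $e$ therefore reduces $F_x$, so that $\partial_eF_x\ge1$. The bounds on the widths at times $a$ and $u$ show that, for given $x$ and $e$, at most $L^2$ of the events $E(x,e,y,y')$ occur at once.

Part 2 of Lemma 3.1 thus applies at $p_c$, with $s=b$. By (6.2), its kernel satisfies $\pi\ge\psi_{p,q}/Q$. Since $u-t\ge g$, we conclude that
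$$
\|\psi_{p,q}\|_2^2\le Q\,L^4\,\theta_{u-t}\,B(b,N_0)\le\frac Q\ell\,B_{t-b}.\qquad\square
$$
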